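\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}

\def\p{\mathfrak p}
\def\fP{\mathfrak P}
\def\Q{\mathbb Q}
\def\Ql{\mathbb Q_\ell}
\def\cO{\mathcal O}
\def\Gal{\operatorname{Gal}}
\def\Frob{\operatorname{Frob}}
\def\tr{\operatorname{tr}}
\def\Lie{\operatorname{Lie}}
\def\End{\operatorname{End}}
\def\codim{\operatorname{codim}}

\begin{document}

\title{Ordinary Primes for Abelian Varieties of Unitary and $GSp_4$ Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Sawin's formula for the density of ordinary primes of an abelian surface to abelian varieties of dimension $2[E:\Q]$ with multiplication by a totally real field $E$, at the primes inert in $E$. For unitary type, with signature $(n-1,1)$ at any number of places, we show that each partial Hasse invariant is nonzero at a proportion at least $1/n$ of the primes in every Chebotarev class preserving the signature, whatever their residue degree. This follows from a sharp inequality for the $p$-th power map, valid for all abelian varieties.
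\end{abstract}

\maketitle

Serre conjectured that an abelian variety over a number field is ordinary at a positive density of primes. For surfaces this is due to Katz and Ogus \cite{ogus}, and Sawin \cite{sawin} computed the density. Their $\ell$-adic method has been extended to certain threefolds and fourfolds with extra endomorphisms \cite{fite}, to many varieties of $GL_2$-type \cite{suh,wz}, and to unitary type with one indefinite place \cite{clmpt}. See also \cite{pink}, and \cite{cl} for K3 surfaces.

We allow any number of indefinite places. Theorem \ref{ladic} contains the main theorem of \cite{sawin}. Its proof is Sawin's, combined with the use of inert primes as in \cite{fite,suh,wz}. That argument needs primes of degree one, endomorphisms defined over the ground field, and a Frobenius element permuting the indefinite places cyclically. Our main result, Theorem \ref{hasse}, needs none of these, and is proved by a transcendence argument. It treats one place at a time, and Corollary \ref{ordinary} gives the cases in which this suffices for ordinary reduction. We do not prove Serre's conjecture in general, and we obtain no ordinary primes for a generic abelian threefold.

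\vspace{10pt}

Let $A$ be an abelian variety over a number field $K\subset\overline\Q$, let $E\subseteq\End(A_{\overline\Q})\otimes\Q$ be a field, and put $n=2\dim A/[E:\Q]$. For $\tau:E\to\overline\Q$, let $\Lie_\tau$ be the $\tau$-eigenspace of $\Lie A_{\overline\Q}$ and $r_\tau$ its dimension. If $E$ is totally real or CM, then $r_\tau+r_{\bar\tau}=n$, and we call the place $\{\tau,\bar\tau\}$ \emph{indefinite} if $0<r_\tau<n$.

For the first theorem, assume that $E$ is totally real or CM, that its action is defined over $K$, and that there is an indefinite place. Assume that either every indefinite place has signature $\{1,n-1\}$, in which case put $k=1$, or every one has signature $\{2,2\}$, in which case put $k=2$. The second case includes every totally real $E$ with $\dim A=2[E:\Q]$.

The space $V=H^1(A_{\overline\Q},\Ql)$ is free of rank $n$ over $E\otimes\Ql$. The group $\Gal(\overline\Q/K)$ acts on $V$ and, by composition, on the set $\mathcal S$ of indefinite places. Let $\mathbf G$ be the Zariski closure of its image in $GL(V)\times\operatorname{Sym}(\mathcal S)$. Call a component of $\mathbf G$ \emph{cyclic} if its elements act on $\mathcal S$ as a single cycle, and call a prime cyclic if its Frobenius does. Taking traces and exterior powers over $E\otimes\Ql$, define a function on $\mathbf G$ by
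\[ \psi(\gamma)=\tr(\gamma,\wedge^kV)\,\tr(\gamma^{-1},\wedge^kV). \]

\begin{theo}\label{ladic}
The upper density of the non-ordinary cyclic primes of $A$ is at most
\[ \frac{\#\{\text{cyclic components of $\mathbf G$ on which $\psi$ is constant}\}}{\#\{\text{components of }\mathbf G\}}. \]
If $k=2$, their density exists and equals this number.
\end{theo}

For a surface and $E=\Q$, all primes are cyclic and $\psi$ is the square of the trace function of \cite[Theorem 1]{sawin}, so we recover that theorem.

\begin{proof}
It suffices to consider good cyclic primes $\p$ of degree one, over large rational primes $p$. The characteristic polynomial of $\Frob_\p$ over $E\otimes\Ql$ has coefficients in $\cO_E$, and its roots are Weil numbers of absolute value $\sqrt p$. Write $\psi(\Frob_\p)=aa'$, where $a,a'\in E$ are the two traces. They are integral away from $p$.

A prime $\lambda\mid p$ of $E$ corresponds to a Frobenius orbit of embeddings. On this orbit $r_\tau$ has a constant value $r$, since the action of $E$ is defined over $K$. The $\lambda$-adic valuations $s_1\le\dots\le s_n$ of the roots are the slopes of $A_\p[\lambda^\infty]$. They lie in $[0,1]$ and have sum $r$, and those at $\bar\lambda$ are the $1-s_i$. If $r$ is $0$ or $n$, the $s_i$ are equal and $aa'$ is integral at $\lambda$. As $\p$ is cyclic, there is only one other $\lambda$ up to complex conjugation, and we now fix it. The valuations $v(a),v(a')$ are integers, since $p$ is unramified in $E$.

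Suppose that $A_\p$ is not ordinary. If $k=1$, we may assume $r=1$. Then $s_n<1$, so $v(a)\ge0$ and $v(a')\ge0$. If $k=2$, then $s_1+s_2>0$ and $s_3+s_4<2$, so $v(a)\ge1$ and $v(a')\ge-1$. Thus the totally real number $aa'$ is an algebraic integer. Its conjugates are bounded by $\binom nk^2$, so it lies in a finite set independent of $\p$.

For a closed conjugation-invariant subvariety $Z\subseteq\mathbf G$, the density of primes with Frobenius in $Z$ is the proportion of components contained in $Z$; see \cite[Propositions 5.9 and 5.12, Corollary 6.10]{serre}. This gives the upper bound.

Now let $k=2$, and suppose that $\psi$ has constant value $c$ on a cyclic component. Then $p^2c\in\cO_E$ for infinitely many $p$, so $c\in\cO_E$. At an ordinary prime we have $v(a)=0$ and $v(a')=-2$. Hence none of our primes with Frobenius in this component is ordinary.
\end{proof}

\begin{cor}\label{connected}
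If the Zariski closure of the Galois image in $GL(V)$ is connected, the non-ordinary cyclic primes have density zero. If moreover $K=\Q$, $E$ is totally real of prime degree $q$, and $\dim A=2q$, the ordinary primes have lower density at least $1/q$.
\end{cor}

\begin{proof}
If $\psi$ were constant on a component, it would equal $\binom nk^2$ everywhere. All $n$ roots at each $\p$ would then coincide, and so lie in $E$. This is impossible at a cyclic prime, where their valuation at $\lambda$ would be $r/n\notin\mathbb Z$. For the second claim, a Sylow $q$-subgroup of a transitive group of degree $q$ has normalizer of order at most $q(q-1)$, so at least $1/q$ of the group consists of $q$-cycles.
\end{proof}

To go further we work with de Rham cohomology. For a set $P$ of primes of a number field $L$, define its \emph{upper mass} to be
\[ \limsup_{x\to\infty}\frac{1}{[L:\Q]\log x}\sum_{\fP\in P,\ p\le x}\frac{\log N\fP}{p}, \]
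where $p$ is the residue characteristic of $\fP$. Unlike density, this takes primes of every degree into account. It is unchanged when $P$ is pulled back to a finite extension.

Let $B$ be an abelian variety of dimension $g$ over $L$, and $B^\natural$ its universal vector extension \cite{mm}. Then $H=H(B)=\Lie B^\natural$ has dimension $2g$ and lies in an exact sequence
\[ 0\to\omega\to H\to\Lie B\to0. \]
Modulo almost every $\fP$, the $p$-th power map $x\mapsto x^{[p]}$ on invariant derivations is a $p$-linear endomorphism of $H$ which kills $\omega$. It therefore induces a $p$-linear map $\varphi_\fP:\Lie B\to H$ modulo $\fP$, functorial in $B$.

\begin{theo}\label{subspace}
Let $\xi\in\Lie B$ be tangent to no proper abelian subvariety of $B_{\overline\Q}$, and let $U\subseteq H$ be a subspace. The set $P$ of primes with $\varphi_\fP(\xi)\in U$ modulo $\fP$ has upper mass at most $\dim U/\dim H$.
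\end{theo}

Equality holds for a CM elliptic curve and $U=\omega$.

The proof belongs to the method of the Chudnovskys \cite{cc} and Bost \cite{bost}, which Tang \cite{tang} applied to sets of primes of density less than one. Our auxiliary functions generalize the functions $z,\zeta,\wp$ of \cite{chud}. Favoring one direction in an interpolation determinant, and reducing its rows by a Frobenius congruence, are ideas from recent work on Siegel zeros \cite{openai,banks}. A different determinant gives ordinary primes for Ramanujan's $\Delta$ in \cite{wyz}.

\begin{proof}
Enlarge $L$ so that all abelian subvarieties of $B$ are defined over it. Replace $(B,\xi,U)$ by its image in a nonzero quotient of $B$ for which $\beta=\dim U/\dim H$ is least. This can only enlarge $P$. We may assume $\beta<1$. For every abelian subvariety $B'$ we now have
\begin{equation}\label{minimal}
\dim H/(U+H(B'))\le 2(1-\beta)\dim B/B'.
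\end{equation}

\emph{The group.} Let $U_1=U\cap\omega$, and let $U_2$ be the image of $U$ in $\Lie B$. Choose a linear section $s:\Lie B\to H$ with $U=U_1\oplus s(U_2)$. Regarding $\Lie B/U_2$ as a vector group, put
\[ G=(B^\natural/U_1)\times(\Lie B/U_2). \]
The projection $\pi:G\to B$ has as kernel a vector group $N$, and $d=\dim G=(3-2\beta)g$. Define $j:\Lie B\to\Lie G$ by $j(t)=(s(t),t)$, with image $W$. The first factor induces an isomorphism $H/U\cong\Lie G/W$. Modulo almost every $\fP$,
\begin{equation}\label{curvature}
j(t)^{[p]}-j(t^{[p]})=\bigl(\varphi_\fP(t)-s(t^{[p]}),\,-t^{[p]}\bigr)\in\Lie N,
\end{equation}
and this vanishes if $\varphi_\fP(t)\in U$. Choose a basis $\partial_1=j(\xi),\partial_2,\dots,\partial_g$ of $W$. These are commuting derivations on $G$.

Compactify the affine bundle $G\to B$ to a projective bundle $\overline G$. Choose a very ample $\mathcal L$ on $B$ such that $\mathcal M=\pi^*\mathcal L\otimes\cO(\overline G\smallsetminus G)$ is very ample. Sections of $\mathcal M^D$ are the sections of $\pi^*\mathcal L^D$ on $G$ of degree at most $D$ on the fibers of $\pi$. Fix a section $\theta$ of $\mathcal L$ with $\theta(0)\ne0$. Dividing a basis of $H^0(\mathcal M)$ by $\theta$ gives functions $f_i$ on the affine open set $G_\theta=\{\theta\ne0\}$ of $G$. Let $R_D$ be the span of the monomials of degree $D$ in the $f_i$.

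Fix $\Lambda\ge1$, and give $\alpha\in\mathbb N^g$ the \emph{weight} $\alpha_1/\Lambda+\alpha_2+\dots+\alpha_g$. Let $D$ be large in terms of $\Lambda$, and put
\[ T=D^{3-2\beta},\qquad r=\dim R_D\asymp T^g. \]
Constants in $\ll$, $\gg$ and $\asymp$ will be independent of $D$ and $\Lambda$. Those in $O(\cdot)$ may depend on $\Lambda$.

\emph{A zero estimate.} We claim that if $0\ne f\in R_D$ and $\partial^\alpha f(0)=0$ for all $\alpha$ of weight at most $w$, then
\begin{equation}\label{zero}
w\ll T\Lambda^{-1/g}.
\end{equation}
We follow Philippon's argument \cite{philippon}, keeping track of the weights. Work over $\mathbb C$ and view $f$ as a section of $\mathcal M^D$. For $0\le i\le d$, let $Z_i\subset G$ be the common zero set of the $\partial^\alpha f$ of weight at most $iw/d$, computed in any local trivialization. These form a decreasing chain of proper closed subsets containing $0$. So some $Z_i$ and $Z_{i+1}$ have a common irreducible component $Y$ through $0$.

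Let $\mathcal I$ be the ideal sheaf on $G$ generated by the functions $x\mapsto(\partial^\alpha f)(x+y)$, for $y\in Y$ and $\alpha$ of weight at most $iw/d$. Its zero set is $\{x:x+Y\subseteq Z_i\}$. If $X$ is a component of this set through $0$, then $X+Y$ is irreducible and lies between $Y$ and $Z_i$, so it equals $Y$. Hence $X$ is the identity component $G'$ of the stabilizer of $Y$, and $G'\ne G$.

For a section $\theta'$ of $\mathcal L$, the theorem of the square makes
\[ x\mapsto f(x+z)\,\theta'(\pi(x-z))^D \]
a section of $\mathcal M^{2D}$, depending holomorphically on $z$ near any given $y\in Y$. By Leibniz's rule, its derivatives in $z$ at $y$, of weight at most $iw/d$, generate $\mathcal I$ as $y$ and $\theta'$ vary. Take $\codim G'$ general linear combinations of these sections. Then $G'$ is a component of their intersection, and B\'ezout's inequality \cite[\S\S12.2--12.3]{fulton} shows that the length of $\cO_G/\mathcal I$ at the generic point of $G'$ is $\ll D^{\codim G'}$.

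Choose a maximal set $J$ such that the $\partial_l$, $l\in J$, are independent modulo $\Lie G'$, with $1\in J$ if $\partial_1\notin\Lie G'$. Put $e=\#J$. Let $\Gamma$ be the set of multi-indices supported on $J$ of weight at most $w/d$. Since $G'+Y\subseteq Z_{i+1}$, each $\partial^\gamma$ with $\gamma\in\Gamma$ maps $\mathcal I$ into the maximal ideal $\mathfrak m$ of the local ring at $G'$. Choose $u_l\in\mathfrak m$ with $\partial_lu_{l'}\equiv\delta_{ll'}$ modulo $\mathfrak m$, for $l,l'\in J$. Imposing the conditions $\partial^\gamma h\in\mathfrak m$ one at a time, in order of total degree, gives a chain of ideals containing $\mathcal I$. The monomials $u^\gamma$ show that each step is strict. So the length is at least $\#\Gamma$, and
\begin{equation}\label{length}
w^e\ll D^{\codim G'},\qquad\text{and}\qquad \Lambda w^e\ll D^{\codim G'}\ \text{ if }1\in J.
\end{equation}

Let $B'=\pi(G')$. The map $B'^\natural\to G/G'$ lands in a vector group, so it is zero. Thus $\Lie G/(W+\Lie G')$ is a quotient of $H/(U+H(B'))$. Also $\dim B/B'\le e$, because $W$ surjects onto $\Lie B$. By \eqref{minimal},
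\[ 0<\codim G'\le e+2(1-\beta)\dim B/B'\le(3-2\beta)e. \]
If $1\in J$, then \eqref{length} gives $\Lambda w^e\ll T^e$ with $1\le e\le g$, which proves \eqref{zero}. Otherwise $\xi\in\Lie B'$, so $B'=B$ and $\codim G'=e$. Then $w\ll D$, which proves \eqref{zero} because $T/D\to\infty$.

\emph{The determinant.} List the multi-indices in order of weight. Keep $\alpha$ if the functional $f\mapsto\partial^\alpha f(0)$ on $R_D$ is independent of the earlier ones. This gives a set $\mathcal A$ of $r$ multi-indices, all of weight $\ll T\Lambda^{-1/g}$ by \eqref{zero}. With $f$ running over a basis of $R_D$ made of monomials, put
\[ \Delta=\det\bigl(\partial^\alpha f(0)\bigr)_{\alpha\in\mathcal A,\,f}\in L^\times. \]
By construction, $\Delta$ is unchanged if we add to each $\partial^\alpha$ a linear combination of operators $\partial^\gamma$ of smaller weight.

Let $S=\sum_{\mathcal A}|\alpha|$ and $S_1=\sum_{\mathcal A}\alpha_1$. The number of $\alpha\in\mathcal A$ with a given first coordinate is $\ll(T\Lambda^{-1/g})^{g-1}$, so $S_1\gg rT\Lambda^{1-1/g}$. On the other hand $S-S_1\ll rT\Lambda^{-1/g}$. Hence
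\begin{equation}\label{sums}
S-S_1\ll S_1/\Lambda,\qquad S_1\gg rT,\qquad |\alpha|=O(T)\ \text{ for }\alpha\in\mathcal A.
\end{equation}

\emph{Archimedean places.} Fix an embedding $L\to\mathbb C$. Let $\vartheta$ be a theta function representing $\theta$, pulled back to $\Lie G(\mathbb C)$, with $\vartheta(0)=1$. The functions $\vartheta\cdot(f_i\circ\exp)$ are entire, have degree at most one along $\Lie N$, and satisfy the functional equation of $\vartheta$ under the periods of $G$. The periods are cocompact modulo $\Lie N$, so these functions are bounded by $\exp(O(1+|z|^2))$.

Multiplying every $f\circ\exp$ by $\vartheta^D$ changes each row by terms of smaller weight. We may therefore compute $\Delta$ from these entire functions. Cauchy's inequality on a polydisc of radius $(T/D)^{1/2}$ in $W$ bounds the entries of row $\alpha$ by $\alpha!\,(T/D)^{-|\alpha|/2}\exp(O(T))$. Thus
\begin{equation}\label{arch}
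\log|\Delta|\le\tfrac12S\log(TD)+O(rT).
\end{equation}

\emph{Finite places.} The coordinate ring of $G_\theta$ is finitely generated and stable under the $\partial_i$. So there is a fixed positive integer $M$ such that $M^{|\alpha|+D}\partial^\alpha f(0)$ is integral for each of our monomials $f$. Enlarge $M$ so that $L$ is unramified outside $M$ and all the data above extend over $\cO_L[1/M]$. At primes dividing $M$ we have $v_\fP(\Delta)\ge-O(rT)$, and elsewhere $v_\fP(\Delta)\ge0$.

Let $p\nmid M$ and $p>\Lambda$. By \eqref{curvature}, there are $\fP$-integral $h_{il}\in L$ and $\nu_i\in\Lie N$ such that
\[ \delta_i:=\partial_i^p-\sum_lh_{il}\partial_l=\nu_i+p\,\delta_i', \]
where $\delta_i'$ preserves the $\fP$-integral functions on $G_\theta$. If $\fP\in P$, we can take $\nu_1=0$. All these operators commute. Write $\alpha=pq+\rho$ with $0\le\rho_i<p$. Since $p>\Lambda$, the operator $\delta^q\partial^\rho$ differs from $\partial^\alpha$ by terms of smaller weight, so we may use it in row $\alpha$.

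A product of more than $D$ of the $\nu_i$ kills $R_D$. So the new row has valuation at least $|q|-D$. If $\fP\in P$, it also has valuation at least $q_1$. Summing over the rows,
\[ v_\fP(\Delta)\ge S/p-r(g+D),\qquad\text{and}\qquad v_\fP(\Delta)\ge S_1/p-r\ \text{ if }\fP\in P. \]

\emph{Conclusion.} Use the first bound for $p\le T/D$ and the second for $T/D<p\le T$. Put
\[ m(D)=\frac1{[L:\Q]}\sum_{\fP\in P,\ T/D<p\le T}\frac{\log N\fP}{p}. \]
The product formula, \eqref{arch}, and the estimates of Chebyshev and Mertens give
\[ S\log(T/D)+S_1m(D)\le\tfrac12S\log(TD)+O(rT). \]
Now $\frac12\log(TD)-\log(T/D)=\beta\log D$. By \eqref{sums}, there is a constant $c$ independent of $\Lambda$ such that
\[ m(D)\le\beta(1+c/\Lambda)\log D+O(1). \]
After rounding, this holds for all large real $D$. The interval $(T/D,T]$ has logarithmic length $\log D$, and it equals $(T^\kappa,T]$ with $\kappa=(2-2\beta)/(3-2\beta)\in(0,1)$. Apart from a bounded interval, $[1,x]$ is a disjoint union of $O(\log\log x)$ such intervals. So $P$ has upper mass at most $\beta(1+c/\Lambda)$. Let $\Lambda\to\infty$.
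\end{proof}

We return to $A$ and $E$, and drop the assumptions made for Theorem \ref{ladic}. Let $L$ be any finite Galois extension of $\Q$ which contains $K$ and all the $\tau(E)$, and over which all endomorphisms of $A$ are defined. For $\sigma\in\Gal(L/\Q)$, the primes of $L$ with arithmetic Frobenius $\sigma$ have mass $1/[L:\Q]$, by Chebotarev's theorem. We say that a property holds for a \emph{proportion at least $\eta$} of them if those where it fails have upper mass at most $(1-\eta)/[L:\Q]$.

Modulo such a prime, the $p$-th power map sends $\Lie_\tau$ to $\Lie_{\sigma\tau}$. When both are lines, this map is the \emph{partial Hasse invariant} at $\tau$.

\begin{theo}\label{hasse}
Suppose that $E=\End(A_{\overline\Q})\otimes\Q$. Let $\sigma\in\Gal(L/\Q)$, and let $0\ne\xi_0\in\Lie_\tau$ be defined over $L$. Then $\xi_0^{[p]}\ne0$ for a proportion at least $r_{\sigma\tau}/n$ of the primes with Frobenius $\sigma$. In particular, if $r_\tau=r_{\sigma\tau}=1$, the partial Hasse invariant at $\tau$ is nonzero for a proportion at least $1/n$ of them.
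\end{theo}

\begin{proof}
Let $c_1,\dots,c_m$ be a basis of $L$ over $\tau(E)$. Put $B=A^m$ and $\xi=(c_1\xi_0,\dots,c_m\xi_0)$. Since $A$ is geometrically simple, a proper abelian subvariety of $B$ is killed by a nonzero homomorphism $(e_1,\dots,e_m):A^m\to A$. If $\xi$ were tangent to it, we would have $\sum\tau(e_i)c_i=0$. So $\xi$ satisfies the hypothesis of Theorem \ref{subspace}.

Let $\omega_{\sigma\tau}$ be the $\sigma\tau$-eigenspace of $\omega\subset H(A)$, and put
\[ U=\{(\sigma(c_1)w,\dots,\sigma(c_m)w):w\in\omega_{\sigma\tau}\}. \]
Then $\dim U=n-r_{\sigma\tau}$ and $\dim H(B)=n[L:\Q]$. Suppose that $\fP$ has Frobenius $\sigma$ and that $\xi_0^{[p]}=0$ modulo $\fP$. Then $\varphi_\fP(\xi_0)\in\omega_{\sigma\tau}$ and $c_i^p\equiv\sigma(c_i)$, so $\varphi_\fP(\xi)\in U$. By Theorem \ref{subspace}, such primes have upper mass at most $(1-r_{\sigma\tau}/n)/[L:\Q]$.
\end{proof}

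An element $\sigma\in\Gal(L/K)$ also acts on the endomorphisms of $A$, and hence on the embeddings of $E=\End(A_{\overline\Q})\otimes\Q$ by $\sigma*\tau=\sigma\circ\tau\circ\sigma^{-1}$.

\begin{cor}\label{ordinary}
Suppose that $E=\End(A_{\overline\Q})\otimes\Q$ is a CM field, that $n\ge3$, and that every $r_\tau$ lies in $\{0,1,n-1,n\}$. Put $\Sigma=\{\tau:r_\tau=1\}$. Let $\sigma\in\Gal(L/\Q)$ satisfy $r_{\sigma\tau}=r_\tau$ for all $\tau$, and assume one of the following:
\begin{itemize}
\item $\Sigma$ has one element;
\item $\sigma$ fixes $K$, and $\Sigma$ is a single orbit of $\tau\mapsto\sigma*\tau$.
\end{itemize}
Then $A$ is ordinary at a proportion at least $1/n$ of the primes with Frobenius $\sigma$. In the second case, the ordinary primes of $K$ have positive lower logarithmic density.
\end{cor}

The condition $r_{\sigma\tau}=r_\tau$ is necessary, since the $p$-th power map is bijective at an ordinary prime. In the first case the residue degree in $K$ is arbitrary. In the second, $\sigma$ need not fix the endomorphisms.

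\begin{proof}
Fix $\tau_0\in\Sigma$. By Theorem \ref{hasse}, it suffices to show that $A$ is ordinary at almost every $\fP$ with Frobenius $\sigma$ where the partial Hasse invariant at $\tau_0$ is nonzero. In the second case, $\sigma$ acts semilinearly on $\Lie A$ modulo $\fP$, commutes with the $p$-th power map, and carries $\Lie_\tau$ to $\Lie_{\sigma*\tau}$. So in both cases the partial Hasse invariants at all $\tau\in\Sigma$ are nonzero.

A prime $\lambda\mid p$ of $E$ corresponds to an orbit of $\tau\mapsto\sigma\tau$, on which $r_\tau$ is constant. If its value is $0$ or $1$, the $p$-th power map is bijective on the Lie algebra of $A_\fP[\lambda^\infty]$. The connected part of this $p$-divisible group is then multiplicative, so the group is ordinary. If the value is $n-1$ or $n$, this reasoning applies to $\bar\lambda$, and $A_\fP[\lambda^\infty]$ is isogenous to the dual of $A_\fP[\bar\lambda^\infty]$. Hence $A_\fP$ is ordinary. Finally, if $\sigma$ fixes $K$, the primes $\fP\cap K$ have degree one.
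\end{proof}

Theorem \ref{subspace} also gives, for an arbitrary abelian variety, the extreme slope predicted by Serre's conjecture at any prescribed place.

\begin{cor}
Let $A$ and $E\subseteq\End(A_{\overline\Q})\otimes\Q$ be arbitrary, and suppose $r=r_\tau>0$. For a proportion at least $1/(nr)$ of the primes $\fP$ of $L$ with trivial Frobenius, the $p$-divisible group $A_\fP[\lambda^\infty]$, with $\lambda=\tau^{-1}(\fP)$, has a nonzero multiplicative part.
\end{cor}

\begin{proof}
Regard $L$ as an $E$-algebra through $\tau$, of dimension $m$. An embedding of $E$-algebras $L\to M_m(E)$ makes $L$ act, up to isogeny, on $(A^r)^m$. The eigenspace of $H((A^r)^m)$ on which this action is scalar multiplication has the form $H(A)_\tau^r\otimes c$ with $c\in L^m$. Let $\xi_1,\dots,\xi_r$ be a basis of $\Lie_\tau$ over $L$, put $\xi=(\xi_1,\dots,\xi_r)\otimes c$, and let $B$ be the smallest abelian subvariety tangent to $\xi$. As $\xi$ is an eigenvector, $B$ is stable under $L$. So the corresponding eigenspace $H_1$ of $H(B)$ has some dimension $n'\le nr$, and $\dim H(B)=n'[L:\Q]$.

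Projecting to $\Lie_\tau^r\cong M_r(L)$ and taking the trace gives a linear form on $H_1$. It takes the value $r$ on a lift of $\xi$, so its kernel $U$ has dimension $n'-1$. If $\fP$ has trivial Frobenius, then $\varphi_\fP(\xi)$ lies in $H_1$, and the value of the form on it is the trace of the $p$-th power map on $\Lie_\tau$ modulo $\fP$. By Theorem \ref{subspace}, this trace is nonzero for a proportion at least $1/n'$ of these primes. At such a prime the $p$-th power map on the Lie algebra of $A_\fP[\lambda^\infty]$ is not nilpotent, which is the claim.
\end{proof}

\end{document}
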